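\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cost}{cost}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\tn}[1]{\|#1\|_{\mathbb T}}

\title{A Sublogarithmic Approximation for Minimum Bisection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized polynomial-time algorithm that approximates Minimum Bisection within a factor of
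$$O\big(\log^{9/10} n\,(\log\log n)^2\big)$$
in every $n$-vertex graph with nonnegative edge costs. The two sides have exactly the prescribed sizes, and no buffer is used. This improves the $O(\log n)$ approximation of R\"acke (2008). Earlier algorithms with ratio $o(\log n)$ on all graphs relax the balance constraint or set aside a buffer of vertices.

The algorithm divides the graph into independent blocks, each containing a small share of the optimal cut. In each block, it finds a few cheap sets whose \emph{average} size is exactly right. A sunflower argument then shows that one set per block can be chosen so that the total size is exactly right.
\end{abstract}

\section{Introduction}

Minimum Bisection is one of the basic problems of graph partitioning. Let $G=(V,E)$ be an undirected graph with $n$ vertices and edge costs $c_{uv}\ge 0$. Write $\delta_G(S)$ for the total cost of the edges with exactly one endpoint in $S$. For an integer $k$, let
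$$\OPT_k=\min_{S\subseteq V:\ |S|=k}\delta_G(S).$$
Minimum Bisection is the case $k=n/2$. In the $b$-Balanced Cut problem, any size between $bn$ and $(1-b)n$ is allowed.

The strongest guarantees known for these problems are \emph{pseudo-approximations}: the output obeys weaker constraints than the optimum with which it is compared. Leighton and Rao~\cite{LR} obtained the ratio $O(\log n)$ by relaxing the balance, and Arora, Rao, and Vazirani~\cite{ARV} improved it to $O(\sqrt{\log n})$. Makarychev, Makarychev, Shan, and Vijayaraghavan~\cite{MMSV} also allow a buffer of relative size $O(\varepsilon)$ between the two sides. Their buffered Cheeger inequality gives a $1/4$-balanced buffered cut whose cost is $O(1/\varepsilon)$ times that of the best $1/3$-balanced cut without a buffer. They identify the comparison between buffered and unbuffered solutions as the caveat of their approach, and they record that the best \emph{true} approximation ratio is $O(\log n)$.

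True approximations have been harder to obtain. Feige and Krauthgamer~\cite{FK} gave the first polylogarithmic ratio, which is $O(\log^{3/2}n)$ when combined with~\cite{ARV}. R\"acke~\cite{Racke} reached $O(\log n)$ by approximating the graph with trees and solving the problem on each tree. Approximation by trees loses $\Omega(\log n)$ even on planar graphs (see~\cite{BFK}). To our knowledge, R\"acke's ratio has not been improved; see~\cite{Haj} for a recent account. In this paper, we improve it by a power of $\log n$.

\subsection{Approximation with Exact Balance}

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm that, given $G$ and $k\in\{0,\dots,n\}$, finds a set $S$ with $|S|=k$ such that, with high probability,
$$\delta_G(S)\le O\big(\log^{9/10}n\,(\log\log n)^2\big)\cdot \OPT_k .$$
\end{theorem}

A vertex of integer weight $w$ can be simulated by attaching $w-1$ leaves to it with edges of prohibitive cost. Trying every admissible $k$ gives the following consequence.

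\begin{corollary}
For every $b\le 1/2$, the $b$-Balanced Cut problem has a true approximation with the same ratio. This holds also with polynomially bounded positive integer vertex weights.
\end{corollary}

We have not optimized the running time, which is a polynomial of large degree. It remains open whether exact balance can be achieved with ratio $O(\sqrt{\log n})$.

\subsection{Notation and Known Tools}

Throughout, $n$ is the size of the input graph, also when we work with a smaller graph. We assume that $n$ is sufficiently large. Logarithms are in base $2$, and
$$h=\lceil \log^{1/5}n\rceil .$$
We assume that edge costs are integers bounded by a polynomial in $n$, up to a common scaling factor. Section~\ref{sec:exact} justifies this. Randomized subroutines are repeated so that all calls succeed with high probability, and the analysis assumes that they do. As usual, we ignore the exponentially small errors of numerical routines.

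We identify a set with its indicator function. For a function $\lambda$ on vertices, we write $\lambda(f)=\sum_u\lambda_uf(u)$. A \emph{measure} is a nonnegative function on vertices. For an edge set $F$, its total cost is $c(F)$, and $\deg_F$ is the measure that gives $u$ the cost of the edges of $F$ at $u$. The cost of the edges between $A$ and $A'$ is $\delta(A,A')$. For $U\subseteq V$, we put $\delta_U(S)=\delta(U\cap S,U\setminus S)$.

We use three known algorithms.

\begin{theorem}[R\"acke \cite{Racke}; see also \cite{AF} and {\cite[Chapter 15]{WS}}]\label{thm:racke}
There is an integer $L=O(\log n)$ and a polynomial-time algorithm that, given $G$, finds a list of trees on the vertex set of $G$, whose edge costs are cut values of $G$, with the following property. For every $S$, all trees $T$ on the list satisfy $\delta_G(S)\le\delta_T(S)$, and at least one satisfies $\delta_T(S)\le L\,\delta_G(S)$.
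\end{theorem}

On a tree, dynamic programming finds the cheapest set of every size. It also handles polynomially bounded integer vertex weights, and additional costs that depend on single vertices.

\begin{theorem}[Bansal et al.\ {\cite[Theorem 2.1(I)]{BFK}}]\label{thm:bfk}
There is a randomized polynomial-time algorithm that, given $G$, measures $\mu,\eta$, and $\beta\in(0,1/2]$, finds a set $A$ with $\mu(A)\le\frac32\beta\mu(V)$ and $\eta(A)>0$ such that
$$\frac{\delta_G(A)}{\eta(A)}\le O\Big(\sqrt{\log n\log(1/\beta)}\Big)\cdot\min\Big\{\frac{\delta_G(X)}{\eta(X)}:\ \mu(X)\le\beta\mu(V),\ \eta(X)>0\Big\},$$
provided that such a set $X$ exists.
\end{theorem}

\begin{theorem}[Bartal \cite{Bartal}]\label{thm:ldd}
Given a semimetric $d$ on at most $n$ points and $\varepsilon>0$, one can sample in polynomial time a partition into sets of diameter at most $\varepsilon$ that separates each pair $u,v$ with probability $O(\log n)\,d(u,v)/\varepsilon$.
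\end{theorem}

\subsection{Overview and Organization}

The proof is built around a relaxed problem: find $q\le 2^{O(h)}$ sets whose average size is exactly $t$ and whose average cost is small. Section~\ref{sec:warmup} shows why this is useful. If the graph consists of many independent blocks and we solve the relaxed problem in each, then the size errors can be made to cancel exactly, apart from $2^{O(h)}$ exceptional blocks. If each block contains a small enough share of the optimal cut, we can afford R\"acke's algorithm on the exceptions.

Our main tool, defined in Section~\ref{sec:hub}, is a \emph{hub decomposition}. It reroutes some edges through new vertices, called hubs, so that the other edges form a graph of width $2^{O(h)}$ times the optimum. Rerouting increases the cost of a cheap cut by a factor of about $\log n/\sqrt h$.

In Section~\ref{sec:average}, we solve the relaxed problem with only a constant further loss. Fourier analysis replaces the exact size constraint with $O(\log n)$ linear constraints that need to hold only approximately. Small width lets us satisfy them by a sequence of minimum cut computations.

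In Section~\ref{sec:exact}, we create the independent blocks. This costs one more hub decomposition and $O(h^2)$ rounds of splitting, each at $O(\sqrt{\log n})$ times the optimum. The losses add rather than multiply. The ratio is therefore about $\log n/\sqrt h+h^2\sqrt{\log n}$, which explains the choice of $h$.

Sections~\ref{sec:sse} and~\ref{sec:hubproof} construct hub decompositions. The gain of $\sqrt h$ comes from a spectral argument that finds a sparse set while exceeding the bound on its measure by a factor of $2^{O(h)}$.

\paragraph{Sources of the techniques.}
Enumerating labels along a decomposition and combining the pieces by dynamic programming is due to Feige and Krauthgamer~\cite{FK}. Our merging steps follow Harrelson, Hildrum, and Rao~\cite{HHR} and R\"acke and Shah~\cite{RS}. Pieces that no cheap cut can split evenly were used for Minimum Bisection by Cygan et al.~\cite{CLPPS}. The semidefinite program in Section~\ref{sec:sse} is from~\cite{BFK}, and the trace argument there adapts that of Arora, Barak, and Steurer~\cite{ABS}. Lemma~\ref{lem:smooth} is a form of the single-scale embedding theorem of~\cite{ARV,Lee,CGR}, for which we give a direct proof. Exchanges between equal subset sums appear in~\cite{ES}. Lemma~\ref{lem:bohr} uses standard arguments about Bohr sets and dissociated sets~\cite{TV}, and the greedy selection in Section~\ref{sec:average} follows Blackwell~\cite{Blackwell}.

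\paragraph{Other related work.}
Li~\cite{Li} recently proved the sharp higher-order Cheeger inequality, whose weaker forms were the starting point of~\cite{MMSV}. Single-exponential parameterized algorithms for Minimum Bisection appear in~\cite{AKW,Kumabe}. The preprint~\cite{OAI} announces constant-factor hardness for uniform Sparsest Cut, a problem that reduces to Minimum Bisection.

\section{Warm up: Cancelling Size Errors}\label{sec:warmup}

Suppose that the graph is a disjoint union of pieces $V_i$, and that the optimal solution takes $t_i$ vertices from $V_i$. The next lemma shows that, in almost all pieces, it suffices to match $t_i$ on average.

\begin{lemma}\label{lem:sunflower}
Let $V_1,V_2,\dots$ be disjoint subsets of an $n$-element set. For each $i$, let $A_{i,1},\dots,A_{i,q_i}$ be subsets of $V_i$, where $1\le q_i\le Q$, and let each of them have a cost. Suppose that their average size is an integer $t_i$ and that their average cost is $C_i$. Then there is a set $I$ of $O(Q^4\log^2n)$ exceptional indices, and a choice of one set $A_{i,j(i)}$ for each $i\notin I$, such that the chosen sets have total size exactly $\sum_{i\notin I}t_i$ and total cost at most $\sum_{i\notin I}C_i$.
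\end{lemma}

\begin{proof}
We treat each value $q$ of $q_i$ separately. The case $q=1$ is trivial, so let $q\ge2$. Define $z_i=(|A_{i,j}|-t_i)_{j\le q}\in\mathbb Z^q$. The coordinates of $z_i$ add up to zero. The sum of the vectors $z_i$ over any set of indices lies in $[-n,n]^q$. So there are at most $2^\ell$ such sums, where $\ell=\lceil q\log(2n+1)\rceil$.

Take any $2q\ell^2$ indices. They have at least $(2q\ell)^\ell$ subsets of size $\ell$, and hence $(q\ell)^\ell>\ell!\,(q-1)^\ell$ of these subsets have the same sum. By the sunflower lemma of Erd\H{o}s and Rado~\cite{ER}, any family of more than $\ell!\,(q-1)^\ell$ sets of size $\ell$ contains $q$ sets whose pairwise intersections are all equal. Removing this common intersection, we get disjoint nonempty index sets $I_1,\dots,I_q$ with the same sum $z$.

For a shift $a$, let every $i\in I_j$ choose $A_{i,j+a}$, with the second index taken modulo $q$. The total size error is the sum of the coordinates of $z$, which is zero. For a uniformly random $a$, index $i$ pays $C_i$ in expectation. Fix the best shift, remove $I_1\cup\dots\cup I_q$, and repeat until fewer than $2q\ell^2$ indices remain. The remaining indices are exceptional.
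\end{proof}

\section{Hub Decompositions}\label{sec:hub}

We now define our main tool and state its guarantee. The proof is in Section~\ref{sec:hubproof}.

\begin{definition}
A \emph{hub decomposition} of $G=(V,E)$ consists of a rooted tree and a set $Z$ of new vertices, called \emph{hubs}, such that:
\begin{enumerate}
\item The nodes are nonempty subsets of $V$. The root is $V$, the leaves are singletons, and the children of a node partition it. A node may have a single child.
\item Each internal node either carries one hub or is \emph{plain}. Among the nodes that carry a given hub, one is an ancestor of all the others.
\end{enumerate}
An edge is \emph{split at} a node if its endpoints lie in different children of that node. The edge is \emph{plain} if that node is plain. The \emph{width} is the maximum, over root-to-leaf paths, of the total cost of the plain edges split on the path.

The \emph{rerouted graph} $G^+$ has vertex set $V\cup Z$. It keeps the plain edges. Each edge $uv$ that is split at a node carrying a hub $z$ is replaced with two edges $uz$ and $zv$, both of cost $c_{uv}$.
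\end{definition}

Rerouting never makes a cut cheaper: $\delta_G(S\cap V)\le\delta_{G^+}(S)$ for all $S\subseteq V\cup Z$.

\begin{theorem}\label{thm:hub}
There are integers
$$W=2^{O(h)}\qquad\text{and}\qquad \rho=O\Big(\frac{\log n\,(\log\log n)^2}{\sqrt h}\Big)$$
and a randomized polynomial-time algorithm that, given $G$ and $\tau>0$, finds a hub decomposition with the following properties.
\begin{enumerate}
\item The width is at most $W\tau$.
\item Each root-to-leaf path has at most $\log n$ nodes and at most $(2\log n)/h$ distinct hubs.
\item For every $S\subseteq V$ with $\delta_G(S)\le\tau$, there is a set $S^+$ with $S^+\cap V=S$ and $\delta_{G^+}(S^+)\le\rho\,\delta_G(S)$.
\end{enumerate}
\end{theorem}

\section{Cuts of the Right Average Size}\label{sec:average}

A \emph{block} is a graph $B$ together with a \emph{fee} $\varphi_B(S)=\sum_{u\in B}\varphi_u(S(u))$, where the numbers $\varphi_u(0)$ and $\varphi_u(1)$ are polynomially bounded nonnegative integers. We also write $B$ for its vertex set. The cost of a set is $\cost_B(S)=\delta_B(S)+\varphi_B(S)$. Fees will account for edges that were removed to make the blocks independent. It is important that the next theorem multiplies the fee only by a constant.

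\begin{theorem}\label{thm:average}
There is a number $Q=2^{O(h)}$ and a randomized polynomial-time algorithm that, given a block $B$, outputs a list of subsets of $B$. For every $S^*\subseteq B$, the list contains
\begin{enumerate}
\item a set of size $|S^*|$ and cost at most $\varphi_B(S^*)+L\,\delta_B(S^*)$;
\item a nonempty sequence of at most $Q$ sets, with repetitions allowed, whose average size is exactly $|S^*|$ and whose average cost is $O\big(\varphi_B(S^*)+\rho\,\delta_B(S^*)\big)$.
\end{enumerate}
\end{theorem}

The rest of the section proves this theorem. Write $\varphi=\varphi_B$. For each tree $T$ from Theorem~\ref{thm:racke} and each size, put on the list a set of that size minimizing $\delta_T+\varphi$. This gives item~1. It also gives item~2 when $\cost_B(S^*)=0$.

Otherwise, we guess $t=|S^*|$, a tree $T$ with $\delta_T(S^*)\le L\,\delta_B(S^*)$, and the value of $\varphi(S^*)+\rho\,\delta_B(S^*)$ up to a factor of two. The algorithm tries all guesses and abandons any for which a step below fails. After rescaling,
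$$\varphi(S^*)+\rho\,\delta_B(S^*)\le1,$$
and our goal is average cost $O(1)$.

The set $S^*$ cuts no edge of $T$ of cost greater than $L$. Identify the endpoints of all such edges, in both $T$ and $B$. In this section, $V$ is the resulting vertex set, and $w_u$ is the number of original vertices in $u$. Define
\begin{align*}
\calK&=\{S\subseteq V:\ w(S)=t,\ \ \delta_T(S)+\varphi(S)\le L\},\\
D&=\{d\in\mathbb Z:\ \text{both $t+d$ and $t-d$ are weights of sets with }\delta_T+\varphi\le4L\}.
\end{align*}
We have $S^*\in\calK$ and $0\in D=-D$. By dynamic programming we can compute $D$. We can also find a member of $\calK$ with a prescribed value at a given vertex, if one exists.

\paragraph{Step 1: Correctable errors.}
A size error $d\in D$ can be cancelled by one extra set of cost at most $4L$. We first give a condition under which an error is a short sum of elements of $D$.

Let $N=n^3$ and $r=\lceil\log N\rceil$. Let $\gamma\in(0,1/4)$ be a parameter, to be fixed in Step~4. Write $\tn{x}$ for the distance from $x$ to the nearest integer. Call $\theta\in\frac1N\mathbb Z/\mathbb Z$ \emph{slow} if $\tn{\theta d}\le\gamma$ for all $d\in D$.

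\begin{lemma}\label{lem:bohr}
We can compute slow $\theta_1,\dots,\theta_r$ such that every integer $s$ with $\max_j\tn{\theta_js}\le1/(4r)$ is congruent modulo $N$ to a sum of at most $r^3/\gamma$ elements of $D$.
\end{lemma}

\begin{proof}
Given a subset of an abelian group of order $N$, greedily choose a maximal part of it whose subset sums are distinct. This part has at most $r$ elements, and it generates the given subset with coefficients in $\{-1,0,1\}$. Apply this to the set of slow elements to get $\theta_1,\dots,\theta_r$, and to $D$ modulo $N$ to get $d_1,\dots,d_r$, padding with zeros. Every slow $\theta$ then satisfies $\tn{\theta s}\le1/4$. Every other $\theta$ satisfies $\tn{\theta d_i}>\gamma/r$ for some $i$.

Let $b=\lceil r/\gamma\rceil$ and $Y=\sum_{i,j\le r}(U_{ij}-U'_{ij})\,d_i$, where all $U_{ij},U'_{ij}$ are independent and uniform on $\{0,\dots,b-1\}$. Then $Y$ is always a sum of at most $r^3/\gamma$ elements of $D$, and $\chi(\theta)=\E e^{2\pi \mathrm i\theta Y}$ is nonnegative. Since $|\E e^{2\pi\mathrm i xU_{ij}}|\le 1/(2b\tn{x})$, we have $\chi(\theta)\le4^{-r}\le N^{-2}$ whenever $\theta$ is not slow. Now
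$$N\cdot\Pr\{Y\equiv s \bmod N\}=\sum_\theta\chi(\theta)\cos(2\pi\theta s).$$
The term $\theta=0$ equals $1$, the other slow terms are nonnegative, and the remaining terms add up to at least $-1/N$. Hence the probability is positive.
\end{proof}

\paragraph{Step 2: Lifting to linear functions.}
Next, we replace $\theta\,w(S)\bmod1$ with a real linear function that is constant on $\calK$ and varies slowly.

\begin{lemma}\label{lem:lift}
For every slow $\theta$, we can compute numbers $\lambda_u\equiv\theta w_u\pmod 1$ and a measure $\kappa$ such that
\begin{enumerate}
\item $\lambda(S)=\lambda(S')$ and $\kappa(S\triangle S')\le44$ for all $S,S'\in\calK$;
\item $|\lambda(A)-\lambda(A')|\le\gamma\big(\frac2L\delta_T(A)+\frac2L\delta_T(A')+\kappa(A\triangle A')\big)$ for all $A,A'\subseteq V$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $S,S'\in\calK$ and $Y\subseteq V$, put $e_{S,S'}(Y)=\sum_{u\in Y}\lambda_u(S(u)-S'(u))$. Exchanging $S$ and $S'$ on $Y$ gives two sets of weights $t\pm\sum_{u\in Y}w_u(S(u)-S'(u))$. Both sets have $\delta_T+\varphi\le4L$ if
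\begin{itemize}
\item[(i)] $\delta_T(Y)\le2L$, or
\item[(ii)] every tree edge leaving $Y$ has an endpoint at which $S$ and $S'$ agree.
\end{itemize}
In either case, $e_{S,S'}(Y)$ is within $\gamma$ of an integer, for any choice of the representatives $\lambda_u$. Since $4\gamma<1$, under (i) or (ii) we have
\begin{equation}\label{eq:snap}
|e_{S,S'}(Y)|\le3\gamma\quad\Longrightarrow\quad|e_{S,S'}(Y)|\le\gamma .
\end{equation}

Root $T$, and let $T_v$ be the subtree at $v$. We choose the numbers $\lambda_v$ from the leaves upward so that
\begin{equation}\label{eq:subtree}
|e_{S,S'}(T_v)|\le\gamma\qquad\text{for all }S,S'\in\calK .
\end{equation}
Suppose first that $S(v)=S'(v)$. Add the subtrees of the children of $v$ one at a time. Each partial union satisfies (ii), and each addition changes $e_{S,S'}$ by at most $\gamma$. So \eqref{eq:snap} gives \eqref{eq:subtree} for this pair, whatever $\lambda_v$ is. If all members of $\calK$ agree at $v$, take $\lambda_v\in[0,1)$. Otherwise, find $S^1,S^0\in\calK$ with $v\in S^1\setminus S^0$. By (i), we can choose $\lambda_v$ so that $|e_{S^1,S^0}(T_v)|\le\gamma$. For any other pair with $v\in S\setminus S'$, write $e_{S,S'}=e_{S,S^1}+e_{S^1,S^0}+e_{S^0,S'}$ and apply \eqref{eq:snap}. This proves \eqref{eq:subtree}. At the root, $\lambda(S)-\lambda(S')$ is an integer of absolute value at most $\gamma$, so it is zero.

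Let $\gamma'=2\gamma/L$. We claim that, for every $Y$,
\begin{equation}\label{eq:allY}
|e_{S,S'}(Y)|\le3\gamma+\gamma'\delta_T(Y).
\end{equation}
Order the tree edges cut by $Y$ by depth. Start from the set $Y_0\in\{\varnothing,V\}$ that agrees with $Y$ at the root, and flip the subtree below each of these edges in turn. This gives sets $Y_0,Y_1,\dots,Y$, where each step adds or removes a whole subtree and $Y_i$ cuts exactly the first $i$ edges. If $\delta_T(Y)\le2L$, then \eqref{eq:snap} and \eqref{eq:subtree} give $|e_{S,S'}(Y)|\le\gamma$ by induction. For general $Y$, recall that each tree edge costs at most $L$. So we can group the cut edges into at most $1+\delta_T(Y)/L$ consecutive batches, each of cost at most $2L$. The change $Y_{i'}-Y_i$ over a batch takes values in $\{-1,0,1\}$ and varies only across edges of the batch. It is therefore a difference of two sets with $\delta_T\le2L$, and it contributes at most $2\gamma$. This proves \eqref{eq:allY}.

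Give each vertex a supply or a demand according to $\lambda_u$, and give each tree edge a capacity equal to $\gamma'$ times its cost. Compute a maximum flow, and let $U$ be the source side of a minimum cut. Let $\lambda'_u$ be the net flow out of $u$ along the tree, and put $\lambda''=\lambda-\lambda'$. All edges leaving $U$ are saturated outward. Moreover, $\lambda''\ge0$ on $U$ and $\lambda''\le0$ outside $U$. Define $\kappa=|\lambda''|/\gamma$. Item~2 follows from $|\lambda'(A)|\le\gamma'\delta_T(A)$.

It remains to bound $\kappa(S\triangle S')$. Let $Y=(S\setminus S')\cap U$, and let $x$ be the cost of the tree edges from $Y$ to $V\setminus U$. The other edges leaving $Y$ are cut by $S$ or $S'$, so they cost at most $2L$. Hence $\lambda'(Y)\ge\gamma'(x-2L)$. By \eqref{eq:allY}, $\lambda(Y)=e_{S,S'}(Y)\le3\gamma+\gamma'(x+2L)$. Subtracting, we get $\lambda''(Y)\le11\gamma$, that is, $\kappa(Y)\le11$. The same argument with signs reversed applies to $(S\setminus S')\setminus U$, and both arguments apply to $S'\setminus S$.
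\end{proof}

\paragraph{Step 3: Finding one set of bounded cost.}
Let $\lambda^j,\kappa^j$ be given by Lemma~\ref{lem:lift} for $\theta_j$, and fix $S_0\in\calK$. Let $H$ be the graph with $\delta_H=\delta_B+\delta_T/L$. Then $\delta_H(S^*)\le2\delta_B(S^*)\le2$. Apply Theorem~\ref{thm:hub} to $H$ with $\tau=2$, and extend $S^*$ to the hubs as in item~3 of that theorem. For $S\subseteq V\cup Z$, define
$$\Gamma(S)=\delta_{H^+}(S)+\varphi(S)+\frac1{44r}\sum_{j=1}^r\kappa^j(S\triangle S_0),
\qquad
\Delta(S)=\Big(\frac{\lambda^j(S)-\lambda^j(S_0)}{\gamma}\Big)_{j\le r}.$$
Here $\varphi$, $\kappa^j$, $\lambda^j$, and $w$ ignore the hubs. We have $\cost_B(S\cap V)\le\Gamma(S)$. With $a=44r^2$, Lemma~\ref{lem:lift} gives
\begin{equation}\label{eq:gamma}
\Gamma(S^*)\le3,\qquad\Delta(S^*)=0,\qquad\|\Delta(S)\|\le a\,(1+\Gamma(S))\quad\text{for all }S.
\end{equation}

A minimum cut computation minimizes $\Gamma$ plus any linear function, but the minimizer may have a huge value of $\Gamma$. Small width lets us use only a part of the minimizer.

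\begin{lemma}\label{lem:oracle}
There is an integer $M=2^{O(h)}$, depending only on $n$, with the following property. Given $y\in\mathbb R^r$ with $\|y\|\le6r^5$, we can find a set $A$ with $\Gamma(A)\le M$ and $\Gamma(A)+\langle y,\Delta(A)\rangle\le6$.
\end{lemma}

\begin{proof}
Put $\psi(S)=\langle y,\Delta(S)\rangle$, and let
$$b=3r^2+2W,\qquad M_0=6r^5a(1+b)+3b,\qquad M=3M_0 .$$
Call a set \emph{cheap} if its value of $\Gamma$ is at most $3$. The \emph{vertices of} a root-to-leaf path are its hubs and the vertex at its leaf. Call a set $U$ \emph{admissible} if
\begin{itemize}
\item for each vertex $u$, some cheap set agrees with $U$ at $u$; and
\item for each two vertices $u\in U$ and $v\notin U$ of one path, some cheap set contains $u$ but not $v$.
\end{itemize}
Minimum cut computations determine which patterns are forbidden. The resulting constraints either fix a vertex or have the form $u\in U\Rightarrow v\in U$. Hence admissible sets are closed under union and intersection. Also, one directed minimum cut computation finds an admissible set $U$ minimizing $2\Gamma+\psi$. Since $S^*$ is admissible, $2\Gamma(U)+\psi(U)\le6$. If $\Gamma(U)\le M_0$, return $U$.

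Suppose that $\Gamma(U)>M_0$. The function $\Gamma$ is a sum of nonnegative terms, one for each edge of $H^+$ and one for each vertex of $V$. For $R\subseteq V$, let $\Gamma_R$ be the sum of the terms of $\Gamma(U)$ that involve a vertex of $R$. This is subadditive in $R$, and $\Gamma_V=\Gamma(U)$. For a single vertex $u$, admissibility bounds its own term by $3$, and it bounds the cost of the cut edges from $u$ to any one hub by $3$. The plain edges at $u$ cost at most $2W$. Thus $\Gamma_{\{u\}}\le b\le M_0$.

Take a lowest node $Y$ with $\Gamma_Y>M_0$. It is not a leaf. Choose a minimal family of its children whose union $R$ has $\Gamma_R>M_0$. Then $\Gamma_R\le2M_0$. Let $\bar R$ consist of $R$ and the hubs that occur only in the subtrees of the chosen children. Let $I$ be the set of hubs on the path from the root to $Y$, including $Y$. Every edge of $H^+$ leaving $\bar R$ either ends in $I$ or is plain, and these plain edges cost at most $2W$ in total.

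We construct an admissible set $S_1$ that agrees with $U$ on $I$. For $u\in I\cap U$ and $v\in I\setminus U$, find a cheap set $S_{uv}$ containing $u$ but not $v$, and put $S_1=\bigcup_u\bigcap_vS_{uv}$. If $I\subseteq U$ or $I\cap U=\varnothing$, use instead a union or an intersection of the cheap sets from the first condition. If $I=\varnothing$, use any cheap set. In all cases $\Gamma(S_1)\le3r^2$, because $\Gamma$ is nonnegative and submodular.

Let $A$ agree with $U$ on $\bar R$ and with $S_1$ elsewhere. Let $U'$ agree with $S_1$ on $\bar R$ and with $U$ elsewhere. Then
$$\Gamma(A)\le\Gamma_R+b\le M,\qquad\Gamma(U')\le\Gamma(U)-\Gamma_R+b .$$
On the vertices of a path ending in $R$, the set $U'$ agrees with $S_1$. On those of any other path, it agrees with $U$. So $U'$ is admissible. Since $\psi$ is affine and $U$ is optimal,
$$\psi(A)-\psi(S_1)=\psi(U)-\psi(U')\le2\big(\Gamma(U')-\Gamma(U)\big)\le2(b-\Gamma_R).$$
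By \eqref{eq:gamma}, $\psi(S_1)\le6r^5a(1+b)$. Therefore $\Gamma(A)+\psi(A)\le\psi(S_1)+3b-\Gamma_R\le0$, and we return $A$.
\end{proof}

\paragraph{Step 4: Balancing the errors.}
Set $q=(r^5a(1+M))^2=2^{O(h)}$ and $\gamma=r^4/(12q)$. This is not circular, since $M$ does not depend on $\gamma$. Starting from $\xi_0=0$, for $i=1,\dots,q$ let $A_i$ be the set given by Lemma~\ref{lem:oracle} for $y=2r^{10}\xi_{i-1}/q$, and put $\xi_i=\xi_{i-1}+\Delta(A_i)$. We claim that
\begin{equation}\label{eq:invariant}
\sum_{j\le i}\Gamma(A_j)+\frac{r^{10}}q\|\xi_i\|^2\le7i .
\end{equation}
This inequality implies $\|\xi_i\|\le3q/r^5$, so the next vector $y$ has norm at most $6r^5$. Step $i$ increases the left-hand side by $\Gamma(A_i)+\langle y,\Delta(A_i)\rangle+r^{10}\|\Delta(A_i)\|^2/q\le6+1$. So \eqref{eq:invariant} holds by induction. Add the sets $A_i\cap V$ to the list.

Let $s=\sum_iw(A_i)-qt$. Modulo $1$, the number $\theta_js$ is $\gamma$ times the $j$-th coordinate of $\xi_q$. Hence $\tn{\theta_js}\le3\gamma q/r^5=1/(4r)$. By Lemma~\ref{lem:bohr}, $s\equiv d_1+\dots+d_p\pmod N$ with $d_i\in D$ and $p\le12q/r\le q$. Both sides have absolute value at most $qn<N/2$, so they are equal.

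For each $i\le p$, the list contains a set of size $t-d_i$ and cost at most $4L$. Together with $A_1,\dots,A_q$, these sets have average size exactly $t$. Their total cost is at most $7q+48qL/r=O(q)$. This proves Theorem~\ref{thm:average} with $Q=2q$. \qed

\section{From Average Size to Exact Size}\label{sec:exact}

We now create the independent blocks needed in Lemma~\ref{lem:sunflower}. To \emph{detach} an edge $uv$ with \emph{label} $b\in\{0,1\}$ means to delete it and add $c_{uv}(|S(u)-b|+|S(v)-b|)$ to the fee. This never decreases the cost of a set.

\begin{lemma}\label{lem:halve}
Given a block $B$ and a measure $\mu$, we can partition $B$ into singletons and sets of measure at most $\frac34\mu(B)$ so that the following holds. For every $S$, there is a label $b$ such that detaching all edges between parts with label $b$ adds at most $O(\sqrt{\log n})\,\delta_B(S)$ to the fee of $S$.
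\end{lemma}

\begin{proof}
If $\mu(B)=0$, use a single part. Otherwise, start with singletons, and let $F$ be the current set of edges between parts. Apply Theorem~\ref{thm:bfk} with $\beta=1/2$ and $\eta=\deg_F$. If the output $A$ satisfies $\delta_B(A)<\deg_F(A)/2$, remove its vertices from their parts, make $A$ a new part, and repeat. The edges of $F$ touching $A$ had cost at least $\deg_F(A)/2$, so $c(F)$ decreases. Thus the process stops in polynomial time.

At the end, $\deg_F(X)\le O(\sqrt{\log n})\,\delta_B(X)$ whenever $\mu(X)\le\mu(B)/2$. This applies to $X=B\cap S$ or to $X=B\setminus S$. With label $0$ or $1$, respectively, the added fee is $\deg_F(X)$.
\end{proof}

A \emph{move} detaches some edges of a block and partitions the block into new blocks with no edges between them. A \emph{search tree} starts with the block $G$, with zero fee. It lists several alternative moves for this block, then several moves for each resulting block, and so on. A \emph{frontier} is a family of blocks obtained from $\{G\}$ by repeatedly replacing a block with the outcome of one of its moves. The blocks of a frontier partition $V$, and $\delta_G(S)\le\sum_B\cost_B(S\cap B)$ for every $S$.

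\begin{lemma}\label{lem:search}
Given $\tau>0$ and $m=2^{O(h)}$, we can build a search tree in polynomial time with the following property. For every $S^*$ with $\delta_G(S^*)\le\tau$, there is a frontier such that $\delta_B(S^*)\le\tau/m$ for each of its blocks $B$, and
$$\sum_B\varphi_B(S^*)\le O\big(\rho+h^2\sqrt{\log n}\big)\,\tau .$$
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:hub} to $G$ and $\tau$. Choose $p=O(h)$ with $(3/4)^p\cdot2W\le1/m$. A \emph{stage} on a block $B$ consists of the following moves.
\begin{enumerate}
\item Choose an internal node $Y$ of the hub decomposition with $|Y\cap B|\ge n^{-1/h}|B|$. Choose a label for each hub on the path from the root to $Y$, including $Y$. Consider the edges of $B$ that are split on this path. Let $F$ be the set of plain edges among them, and detach each of the others with the label of its hub.
\item Repeat $p$ times: apply Lemma~\ref{lem:halve} with the measure $\deg_F$ to each current block, choose a label for that block, and split it.
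\item In each resulting block $B'$, detach the remaining edges of $F$ with label $0$. Partition $B'$ into $B'\setminus Y$ and its intersections with the children of $Y$.
\end{enumerate}
The last partition leaves no edges between its parts, because all such edges are split on the path to $Y$. Since $\deg_F(B)\le2W\tau$, every block $B'$ in item~3 is a singleton or has $\deg_F(B')\le\tau/m$.

The search tree contains all possible choices for $\lceil\log m\rceil+h+1=O(h)$ successive stages. Nodes of the same depth are disjoint, so there are at most $n^{1/h}\log n$ choices for $Y$. There are at most $n^{2/h}$ choices for the hub labels. Therefore, the number of blocks at one level of the search tree that contain a given vertex is at most
$$\big(n^{3/h}\cdot2^p\log n\big)^{O(h)}=n^{O(1)}\cdot2^{O(h^2)}=n^{O(1)} .$$

We now describe the frontier for $S^*$. Call $\delta_B(S^*)$ the \emph{share} of $B$. We stop at a block as soon as its share is at most $\tau/m$, even in the middle of a stage. In item~1, we take a lowest node $Y$ such that $|Y\cap B|\ge n^{-1/h}|B|$ and the edges inside $Y\cap B$ account for more than half of the share of $B$. The root satisfies these conditions, and no leaf does. We label the hubs according to the extension of $S^*$ in Theorem~\ref{thm:hub}. In item~2, we take the labels from Lemma~\ref{lem:halve}.

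By the choice of $Y$, each block at the end of a stage has at most half the share of $B$, or fewer than $n^{-1/h}|B|$ vertices. So we stop everywhere within the allowed number of stages.

Finally, we bound the fees. An edge detached in item~1 contributes exactly the cost that its two replacement edges contribute to the extended cut in $G^+$. Each edge is detached at most once, so item~1 contributes at most $\rho\tau$ over all stages. The shares of disjoint blocks add up to at most $\tau$, so each of the $O(h^2)$ rounds in item~2 contributes $O(\sqrt{\log n})\,\tau$. Item~3 is applied only to blocks $B'$ of share greater than $\tau/m$, and it adds at most $\deg_F(B')\le\tau/m$ for each of them. So it contributes at most $\tau$ per stage.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
R\"acke's algorithm either finds a solution of cost zero or estimates $\OPT_k$ within a factor of $L$. By trying a few values, we may assume that we know $\tau_0\in[\OPT_k,2\OPT_k]$. Replace each cost $c$ with $\lceil n^2\min(c/\tau_0,n)\rceil$. An optimal set $S^*$ now costs at most $\tau=2n^2$. A set of new cost less than $n^3$ cuts no truncated edge, so its original cost is at most $\tau_0/n^2$ times its new cost. It therefore suffices to find a set of size $k$ whose new cost is at most $\tau$ times the claimed ratio.

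Take $Q$ from Theorem~\ref{thm:average}. Let $m=2^{O(h)}$ be $L$ times the bound on the number of exceptional indices in Lemma~\ref{lem:sunflower}. Build the search tree of Lemma~\ref{lem:search}, and compute the list of Theorem~\ref{thm:average} for each of its blocks.

The algorithm chooses a frontier, and one listed set in each of its blocks, so that the total size is $k$ and the sum of the block costs is minimum. This is done by dynamic programming from the bottom of the search tree. For each block and each size, the best solution is either a listed set or, for one of the moves, a combination of solutions for the resulting blocks. The best combination is found by a knapsack computation. The output is the union of the chosen sets.

To bound its cost, take the frontier given by Lemma~\ref{lem:search} for $S^*$. In each block $B$, take the sequence from item~2 of Theorem~\ref{thm:average} for $S^*\cap B$, and apply Lemma~\ref{lem:sunflower}. In each exceptional block, use the set from item~1, which costs at most $\varphi_B(S^*)+L\tau/m$. The total size is $\sum_B|S^*\cap B|=k$. The total cost is at most
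$$O\Big(\sum_B\varphi_B(S^*)+\rho\sum_B\delta_B(S^*)\Big)+\tau=O\big(\rho+h^2\sqrt{\log n}\big)\,\tau=O\big(\log^{9/10}n\,(\log\log n)^2\big)\,\tau .\qedhere$$
\end{proof}

\section{Finding Small Sparse Sets}\label{sec:sse}

It remains to prove Theorem~\ref{thm:hub}. The construction is recursive, and the loss at each level must depend on how much the pieces shrink at that level, rather than on $n$. The next theorem provides such a bound. It finds a sparse set that either has small measure or can be broken into pieces with few vertices.

\begin{theorem}\label{thm:sse}
There is an absolute constant $C$ and a randomized polynomial-time algorithm with the following guarantee. The input is a graph on a set $U$, a measure $\mu$, and numbers $\Lambda,s>0$ and $g\ge\max\{h,\log(|U|/s)\}$. Put $\alpha=Cg/\sqrt h$. The algorithm returns $\phi\in[0,\infty]$ such that
$$\delta_U(X)\ge\phi\,\mu(X)\qquad\text{whenever }0<\mu(X)\le\Lambda .$$
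If $\phi<\infty$, it also returns a set $A$ with $\mu(A)>0$ and $\delta_U(A)\le\alpha\phi\,\mu(A)$, such that either
\begin{itemize}
\item[(a)] $\mu(A)\le2^{4h}\Lambda$, or
\item[(b)] $A$ comes with a partition into sets of at most $s$ vertices, and the edges between these sets cost at most $\alpha\phi\,\mu(A)\log n$.
\end{itemize}
\end{theorem}

We first show that vectors whose \emph{squared} distances form a metric are close to a map that is Lipschitz for that metric.

\begin{lemma}\label{lem:smooth}
Let $y_u$ be finitely many vectors with $\|y_u\|^2\le2$ such that $d(u,v)=\|y_u-y_v\|^2$ satisfies the triangle inequality. Let $g\ge1$, and let $\calN$ be a set of at most $2^g$ indices with distinct vectors, such that $d(u,\calN)\le3\varepsilon$ for all $u$. Then there are vectors $F_u$ with
$$\|F_u-y_u\|\le2\sqrt\varepsilon\qquad\text{and}\qquad\|F_u-F_v\|\le\frac{2\sqrt g}{\varepsilon}\,d(u,v).$$
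\end{lemma}

\begin{proof}
Let $K=2\sqrt g/\varepsilon$, and let $\omega$ be a standard Gaussian vector. Define
$$f_u(\omega)=\max_{z\in\calN}\big(\langle\omega,y_z\rangle-K\,d(u,z)\big),\qquad F_u=\E[\,\omega f_u(\omega)\,].$$
The triangle inequality gives $|f_u-f_v|\le K\,d(u,v)$. Hence $\langle x,F_u-F_v\rangle\le K\,d(u,v)\E|\langle x,\omega\rangle|\le K\,d(u,v)$ for every unit vector $x$. This is the second bound.

Let $z^*$ be the maximizer in $f_u$, which is unique almost surely. Gaussian integration by parts gives $F_u=\E\nabla f_u=\E y_{z^*}$. By the usual bound on the maximum of Gaussian variables,
$$-3\varepsilon K\le\E f_u\le\E\max_{z\in\calN}\langle\omega,y_z\rangle-K\E d(u,z^*)\le2\sqrt g-K\E d(u,z^*).$$
Therefore $\|F_u-y_u\|^2\le\E d(u,z^*)\le4\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sse}]
\textbf{Step 1: The embedding.}
Choose vectors $y_u$ minimizing $\sum_{uv}c_{uv}d(u,v)$, where $d(u,v)=\|y_u-y_v\|^2$. The constraints are the triangle inequalities for squared distances on $\{y_u\}\cup\{0\}$, and
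$$\sum_u\mu_u\|y_u\|^2=1,\qquad\sum_v\mu_v\langle y_u,y_v\rangle\le\Lambda\|y_u\|^2\quad\text{for all }u.$$
The triangle inequalities imply $\langle y_u,y_v\rangle\ge0$. Let $\phi$ be the value of this semidefinite program, or $\infty$ if it is infeasible. A set $X$ with $0<\mu(X)\le\Lambda$ gives the solution $y_u=X(u)/\sqrt{\mu(X)}$, so $\delta_U(X)\ge\phi\,\mu(X)$.

Discard edges of cost zero. If a connected component has measure in $(0,\Lambda]$, return it. Otherwise every such $X$ cuts an edge, so we may raise $\phi$ to at least the minimum edge cost divided by $\mu(U)$. Thus we assume $0<\phi<\infty$.

Let $V_R=\{u:R\le\|y_u\|^2<2R\}$. Then $\int_0^\infty\mu(V_R)\,dR=1/2$. Since $\big|\|y_u\|^2-\|y_v\|^2\big|\le d(u,v)$,
$$\int_0^\infty\Big(\delta_U(V_R)+\sum_{uv\subseteq V_R}c_{uv}\frac{d(u,v)}R\Big)\,dR\le\Big(\frac32+\ln2\Big)\phi .$$
Choose $R$ such that $\mu(V_R)>0$ and the integrand is at most $5\phi\,\mu(V_R)$. Divide all vectors by $\sqrt R$, and rescale $d$ accordingly. Now $1\le\|y_u\|^2<2$ on $V_R$. The matrix $(\mu_v\langle y_u,y_v\rangle)_{u,v\in V_R}$ is nonnegative and has row sums at most $2\Lambda$, so its spectral radius is at most $2\Lambda$. Equivalently,
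\begin{equation}\label{eq:frame}
\sum_{u\in V_R}\mu_u\langle y_u,x\rangle^2\le2\Lambda\|x\|^2\qquad\text{for all vectors }x.
\end{equation}

\medskip\noindent\textbf{Step 2: Choosing centers.}
Let $\varepsilon=10^{-3}$. Call $u\in V_R$ \emph{crowded} if its closed ball of radius $\varepsilon$ in $(V_R,d)$ has more than $s$ vertices. Let $\calN$ be a maximal set of crowded vertices with disjoint balls. Then $|\calN|\le2^g$, and every crowded vertex is within distance $2\varepsilon$ of $\calN$.

Split $V_R$ into $V'=\{u\in V_R:d(u,\calN)\le\zeta\}$ and $V''=V_R\setminus V'$. By averaging over $\zeta\in[2\varepsilon,3\varepsilon]$, we can ensure that both sets have boundary $O(\phi)\,\mu(V_R)$. If $\mu(V'')\ge\mu(V_R)/2$, return $A=V''$ with a partition from Theorem~\ref{thm:ldd}. Its parts have at most $s$ vertices, since no vertex of $V''$ is crowded. Its expected cost is $O(\phi\log n)\,\mu(A)$, which gives outcome~(b).

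Otherwise $\mu(V')\ge\mu(V_R)/2$. If $\mu(V')\le2^{4h}\Lambda$, return $V'$. From now on, assume $\mu(V')>2^{4h}\Lambda$. Give the edges inside $V'$ positive lengths $\ell_{uv}\ge d(u,v)$ with $\sum c_{uv}\ell_{uv}=O(\phi)\,\mu(V')$, and define
$$\calE(f)=\sum_{uv\subseteq V'}\frac{c_{uv}}{\ell_{uv}}\,\|f(u)-f(v)\|^2 .$$
The map $F$ given by Lemma~\ref{lem:smooth} on $V'$ satisfies $\calE(F)\le\lambda\,\mu(V')/32$, where $\lambda$ is a sufficiently large constant multiple of $g\phi$.

\medskip\noindent\textbf{Step 3: One localized function.}
Let $\nu$ be the restriction of $\mu$ to a subset of $V'$, with total mass $m\ge\mu(V')/2$. We find a function $p:V'\to[0,1]$ such that
\begin{equation}\label{eq:bump}
0<\nu\{p=1\},\qquad\nu\{p>0\}\le2^{4h}\Lambda,\qquad\calE(p)\le O(g\lambda/h)\,\nu\{p=1\}.
\end{equation}

Extend each function on the support of $\nu$ to $V'$ so as to minimize $\calE$. The resulting energy is $\langle f,\calL f\rangle$, where $\calL$ is a graph Laplacian on $L^2(\nu)$, obtained by a Schur complement. In particular, $e^{-t\calL}$ preserves nonnegativity and integrals.

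Divide $V'$ into cells according to the nearest center in $\calN$. Let $\Pi$ be the orthogonal projection in $L^2(\nu)$ onto the functions that are constant on cells. Let $P$ be the projection onto the eigenvectors of $\calL$ with eigenvalues at most $\lambda$. We apply these operators to vector-valued functions coordinatewise. In the norm of $L^2(\nu)$,
$$\|y\|\ge\sqrt m,\qquad\|y-F\|\le2\sqrt{\varepsilon m},\qquad\|y-\Pi y\|\le\sqrt{3\varepsilon m},\qquad\|F-PF\|\le\sqrt m/4 .$$
Hence $\|P\Pi y\|\ge\|PF\|-\|F-\Pi y\|\ge(3/4-6\sqrt\varepsilon)\sqrt m\ge\sqrt m/2$. On the other hand, \eqref{eq:frame} gives $\|P\Pi y\|^2\le2\Lambda\tr(\Pi P\Pi)$. So $\tr(\Pi P\Pi)\ge m/(8\Lambda)\ge1$.

Let $\Theta(t)=\tr(\Pi e^{-2t\calL}\Pi)$, and take $t=h/\lambda$. Then $\Theta(0)\le2^g$ and $\Theta(t)\ge e^{-2h}m/(8\Lambda)\ge e^{-2h}$. The function $\Theta$ is a nonnegative combination of exponentials, so $\ln\Theta$ is convex. Thus
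$$-\frac{\Theta'(t)}{\Theta(t)}\le\frac{\ln\Theta(0)-\ln\Theta(t)}t\le\frac{3g\lambda}h .$$
For each cell $Y$ of positive measure, let $f_Y=e^{-t\calL}\mathbf 1_Y/\sqrt{\nu(Y)}\ge0$. Then
$$\sum_Y\|f_Y\|_2^2=\Theta(t),\qquad\sum_Y\calE(f_Y)=-\frac{\Theta'(t)}2,\qquad\sum_Y\|f_Y\|_1^2=m\le8e^{2h}\Lambda\,\Theta(t).$$
By averaging, one of these functions $f$ satisfies both $\calE(f)\le(3g\lambda/h)\|f\|_2^2$ and $\|f\|_1^2\le16e^{2h}\Lambda\|f\|_2^2$.

Let $a_0=\|f\|_2^2/(8\|f\|_1)$. By Markov's inequality, $\nu\{f>a_0\}\le128e^{2h}\Lambda\le2^{4h}\Lambda$. Values below $2a_0$ contribute at most a quarter of $\|f\|_2^2$. For $a\in\{a_0,2a_0,4a_0,\dots\}$, put $p_a=\min\{1,\max\{0,f/a-1\}\}$. Then
$$\sum_aa^2\,\calE(p_a)\le\calE(f),\qquad\sum_aa^2\,\nu\{p_a=1\}\ge\frac3{64}\|f\|_2^2 .$$
So some $p_a$ satisfies \eqref{eq:bump}.

\medskip\noindent\textbf{Step 4: Thresholding.}
Construct $p_1,p_2,\dots$ by Step~3. For $p_i$, let $\nu$ be the restriction of $\mu$ to the vertices of $V'$ at which no earlier function equals $1$. Stop when this mass falls below $\mu(V')/2$. There are at most $n$ functions, and $\sum_i\calE(p_i)=O(g^2\phi/h)\,\mu(V')$.

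Choose independent uniform thresholds $\zeta_i\in(0,1)$, and let $A_i=\{p_i^2>\zeta_i\}\setminus\bigcup_{j<i}A_j$. The set $A_i$ avoids every vertex at which an earlier function equals $1$, so $\mu(A_i)\le2^{4h}\Lambda$. Also, $\sum_i\mu(A_i)\ge\mu(V')/2$.

Consider an edge $uv$ inside $V'$, and let $b_i=\max\{p_i(u),p_i(v)\}$. The probability that some $A_i$ cuts this edge is
$$\sum_i|p_i(u)^2-p_i(v)^2|\prod_{j<i}(1-b_j^2)\le2\Big(\sum_i(p_i(u)-p_i(v))^2\Big)^{1/2}.$$
Here we used the Cauchy--Schwarz inequality and $\sum_ib_i^2\prod_{j<i}(1-b_j^2)\le1$. Applying Cauchy--Schwarz again, now over the edges, we get
$$\E\sum_i\delta_U(A_i)\le\delta_U(V')+4\Big(\sum_{uv\subseteq V'}c_{uv}\ell_{uv}\Big)^{1/2}\Big(\sum_i\calE(p_i)\Big)^{1/2}=O\Big(\frac{g\phi}{\sqrt h}\Big)\mu(V').$$
With probability at least $1/2$, one of the sets $A_i$ gives outcome~(a).
\end{proof}

\section{Hub Decompositions -- Proofs}\label{sec:hubproof}

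In this section, we prove Theorem~\ref{thm:hub}. The construction is recursive. We call the nodes at which a recursive call starts \emph{territories}. The root is a territory, and a singleton territory is a leaf. Consider a territory $Y$ with at least two vertices, and put
$$s_j=2^{-2^jh}\,|Y|,\qquad\ell=\lceil\log n\rceil,\qquad J=\lceil\log\log n\rceil,\qquad\Lambda_0=\ell^{J+1}.$$
Note that $\log\Lambda_0=O((\log\log n)^2)$. For the analysis, fix a set $S$ with $\delta_G(S)\le\tau$. The construction does not depend on $S$.

\paragraph{Step 1: Removing cheap cuts.}
Start with the single part $Y$. For each part $P$ and each size between $s_0$ and $|P|-s_0$, use Theorem~\ref{thm:racke} on $G[P]$ to look for a set of that size with boundary at most $L\tau$. If one is found, split $P$ along it and repeat. There are at most $2^h$ splits. Make $Y$ a plain node whose children are the final parts. The edges split at $Y$ cost at most $2^hL\tau$.

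A final part with at most $\max\{1,2s_0\}$ vertices becomes a territory. Let $P$ be any other final part. Since $\delta_P(S)\le\tau$ and no further split was found, one of the sets $P\cap S$ and $P\setminus S$ has fewer than $s_0$ vertices. Call it $X$, and let $\sigma=\delta_P(X)=\delta_P(S)$.

Create a hub $z$ for $P$, and put $z$ in $S^+$ exactly when $X=P\setminus S$. If a set $F$ of edges inside $P$ is rerouted through $z$, its contribution to $\delta_{G^+}(S^+)$ is $\deg_F(X)$.

\paragraph{Step 2: Local search.}
We maintain a partition of $P$ into \emph{pieces}, each with a \emph{class} $j\ge0$. A piece of class $0$ has at most $\max\{1,2s_0\}$ vertices. A piece of class $j\ge1$ has at most $s_j$ vertices. In particular, all classes are at most $J$. Initially, the pieces are singletons of class $0$.

Let $U_j$ be the union of the pieces of class at least $j$. Let $F_j$ be the set of edges between different pieces for which the smaller of the two classes is $j$. Define
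$$\Phi=\sum_j\ell^{-j}\,c(F_j).$$
We run the merging procedure below, and then the extraction procedure for each $j\le J$. Whenever the pieces change, we discard all extracted sets and start again with merging. Each change decreases $\Phi$. Since the edge costs are polynomially bounded integers and $\ell^J\le n$, there are polynomially many changes.

\medskip\noindent\emph{Merging.}
Apply Theorem~\ref{thm:bfk} to $G[P]$ with the counting measure, $\beta=s_0/|P|$, and $\eta=\sum_j\ell^{-j}\deg_{F_j}$. Here $2^{-h}\le\beta<1/2$, so the approximation factor is at most $\ell/2$. If the output $A$ satisfies $\delta_P(A)<\eta(A)/2$, remove its vertices from their pieces and make $A$ a piece of class $0$. The edges touching $A$ contributed at least $\eta(A)/2$ to $\Phi$, and now they contribute $\delta_P(A)$. So $\Phi$ decreases. If no merge takes place, then $\eta(X)\le\ell\sigma$, and hence
\begin{equation}\label{eq:crude}
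\deg_{F_j}(X)\le\Lambda_0\,\sigma\qquad\text{for all }j.
\end{equation}

\medskip\noindent\emph{Extraction for class $j$.}
Start with the remainder $R=U_j$. Apply Theorem~\ref{thm:sse} to $G[U_j]$, where $\mu$ is the restriction of $\deg_{F_j}$ to $R$, and
$$\Lambda=\Lambda_0\tau,\qquad s=s_{j+1},\qquad g=2^{j+1}h .$$
The factor in that theorem is $\alpha_j=C2^{j+1}\sqrt h$. There are three cases.
\begin{itemize}
\item If $\alpha_j\phi>1/8$, stop.
\item Otherwise, in outcome~(a), find $A'\subseteq A\cap R$ with $\mu(A')>0$ that minimizes $\delta_R(A')/\mu(A')$. This is a parametric minimum cut problem~\cite{GGT}. \emph{Extract} $A'$, that is, record it and remove it from $R$. Then repeat.
\item Otherwise, in outcome~(b), remove the vertices of $A$ from their pieces, and make the parts of $A$ pieces of class $j+1$. This changes $\Phi$ by at most
$$\ell^{-j}\Big(-\frac{\deg_{F_j}(A)}2+\frac{\mu(A)}8+\frac{\mu(A)}8\Big)<0 .$$
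The three terms account for the old edges of $F_j$ touching $A$, the edges from $A$ to $U_j\setminus A$, and the edges between the new pieces. Edges from $A$ to $P\setminus U_j$ keep their contribution.
\end{itemize}

Consider the final pass, in which the pieces do not change. Let $E_j$ consist of the edges of $G[U_j]$ that leave a set extracted for class $j$, together with the edges of $F_j$ inside the final remainder. Put $\sigma_j=\delta_{U_j}(X)$.

\begin{claim}\label{cl:fee}
We have $\deg_{E_j}(X)=O(\sigma+\alpha_j\sigma_j\log\Lambda_0)$.
\end{claim}

\begin{proof}
Write $\mu=\deg_{F_j}$. Let $A_i$ be the $i$-th extracted set, and let $R_i$ be the remainder just before its extraction. Put $m_i=\mu(X\cap R_i)$ and $\phi_i=\delta_{R_i}(A_i)/\mu(A_i)$. By \eqref{eq:crude}, $m_i\le\Lambda_0\sigma\le\Lambda$. So, when $m_i>0$, the guarantee of Theorem~\ref{thm:sse} for $X\cap U_j$ gives $\phi_i\le\min\{1,\alpha_j\sigma_j/m_i\}$.

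By the choice of $A_i$, we have $\delta_{R_i}(A_i\setminus X)\ge\phi_i\,\mu(A_i\setminus X)$. Subtracting this from $\delta_{R_i}(A_i)=\phi_i\,\mu(A_i)$ gives
$$\delta(A_i\cap X,R_{i+1})\le\phi_i\,(m_i-m_{i+1})+\delta_{A_i}(X).$$
An edge $uv$ with $u\in A_i$ and $v\in R_{i+1}$ satisfies $X(u)+X(v)\le2X(u)+|X(u)-X(v)|$. Hence the edges leaving extracted sets contribute at most
$$2\sigma_j+2\sum_i\phi_i\,(m_i-m_{i+1})\le2\sigma_j+2\int_0^{\Lambda_0\sigma}\min\Big\{1,\frac{\alpha_j\sigma_j}x\Big\}\,dx\le4\sigma+2\alpha_j\sigma_j\ln\Lambda_0$$
to $\deg_{E_j}(X)$. The edges of $F_j$ inside the final remainder $R$ contribute at most $\mu(X\cap R)$. By the stopping rule, this is at most $8\alpha_j\sigma_j$.
\end{proof}

\paragraph{Step 3: Building the tree.}
The \emph{$j$-fragments} of a subset of $U_j$ are its intersections with the individual pieces of class $j$ and its intersection with $U_{j+1}$. Every edge between different $j$-fragments belongs to $F_j$. Empty sets are omitted below.

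Declare $P$ a node of level $0$. A node $N\subseteq U_j$ of level $j$ carries the hub $z$. Its children are the sets $N\cap A$, where $A$ ranges over the sets extracted for class $j$, and the $j$-fragments of $N\cap R$, where $R$ is the final remainder for class $j$. Each set $N\cap A$ is a plain node, whose children are its $j$-fragments. A fragment inside $U_{j+1}$ is a node of level $j+1$. A fragment inside a piece of class $j$ is a new territory.

We now verify the three properties in Theorem~\ref{thm:hub}.

\medskip\noindent\emph{Depth.}
Each new territory is a singleton or has at most $2^{1-h}|Y|$ vertices. So a root-to-leaf path meets at most $(2\log n)/h$ territories other than its leaf. Each of them contributes at most one hub and $O(J)$ nodes to the path. This proves item~2.

\medskip\noindent\emph{Width.}
The edges split at a plain node $N\cap A$ cost at most $\deg_{F_j}(A)\le2^{4h}\Lambda_0\tau$. The edges split at a territory cost at most $2^hL\tau$. A path has at most $\log n$ nodes, so the width is $2^{O(h)}\tau$. This proves item~1.

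\medskip\noindent\emph{Cost.}
Every edge split at a node of level $j$ belongs to $E_j$. We have $\sigma_0=\sigma$ and $J\le\log\Lambda_0$. Thus, by Claim~\ref{cl:fee}, the edges at $z$ contribute at most
$$\sum_{j\le J}\deg_{E_j}(X)=O\Big(\frac{\log\Lambda_0}{\sqrt h}\Big)\sum_{j\le J}2^jh\,\sigma_j$$
to $\delta_{G^+}(S^+)$. For an edge $e$ inside $P$ that is cut by $S$, let $j(e)$ be the smaller of the classes of its endpoints. The edge is counted in $\sigma_j$ only for $j\le j(e)$. We can therefore pay for $z$ by charging $O(\log\Lambda_0/\sqrt h)\cdot2^{j(e)}h\,c_e$ to each such edge.

Fix an edge $e$, and follow the territories that contain both of its endpoints. If $e$ is charged in one territory and also lies in the next, then the next territory is contained in a piece of class $j(e)$. The logarithm of the territory's size then drops by at least $2^{j(e)}h-1$. For a charge in the last territory, $2^{j(e)}h\le\log n$, because a nonempty piece of class $j(e)$ exists. So the numbers $2^{j(e)}h$ add up to $O(\log n)$ over all charges to $e$.

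The plain edges contribute at most $\delta_G(S)$. Altogether,
$$\delta_{G^+}(S^+)\le O\Big(\frac{\log n\,\log\Lambda_0}{\sqrt h}\Big)\,\delta_G(S)=O\Big(\frac{\log n\,(\log\log n)^2}{\sqrt h}\Big)\,\delta_G(S).$$
This proves item~3 and completes the proof of Theorem~\ref{thm:hub}. \qed

\end{document}
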